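\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Cay}{\mathcal{C}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}

\title{Area-enlargeability and the reduced index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed area-enlargeable spin manifold. We prove that its
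Dirac index has infinite order in the $K$-theory of the group
$C^*$-algebra given by any exact correspondence crossed product.
Exactness cannot be dropped: in every dimension $n\geq4$ we construct
such a manifold, area-enlargeable by means of an infinite cover, whose
index vanishes in the reduced real group $C^*$-algebra.

These manifolds are not enlargeable, which settles a question left open
by Hanke and Schick. They also disprove the stable
Gromov-Lawson-Rosenberg conjecture in its formulation with the reduced
algebra.
\end{abstract}

\section{Introduction}

\subsection{Area-enlargeability and the index obstruction}

The Dirac operator of a closed connected spin manifold $M^n$ with
fundamental group $\pi$ has indices
\[
 \alpha_{max}(M)\in K_n(C^*_{max}\pi),\qquad
 \alpha_{red}(M)\in K_n(C^*_{red}\pi),
\]
and real refinements $\alpha^\R_{max}(M)$ and $\alpha^\R_{red}(M)$. Each
of them obstructs positive scalar curvature \cite{Ro}. Gromov and Lawson
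\cite{GL} obtained obstructions from the following largeness conditions.

\begin{definition}
A closed connected oriented Riemannian manifold $M^n$ is
\emph{enlargeable} if for each $\epsilon>0$ some connected cover
$\overline M$ has a smooth map $f\colon\overline M\to S^n$ which is
constant outside a compact set, has non-zero degree, and satisfies
$\norm{df}\leq\epsilon$. It is \emph{area-enlargeable} if this holds with
the last condition weakened to $\norm{\Lambda^2df}\leq\epsilon$.
\end{definition}

Hanke and Schick proved that $\alpha_{max}(M)\neq0$ for area-enlargeable
spin manifolds, first for finite covers \cite{HS1} and then for arbitrary
ones \cite{HS2}. Hanke, Kotschick, Roe and Schick proved that
$\alpha_{red}(M)\neq0$ for enlargeable spin manifolds
\cite[Theorem 1.7]{HKRS}. As they point out, neither theorem contains the
other. The natural common generalization would say that
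$\alpha_{red}(M)\neq0$ for all area-enlargeable spin manifolds.

Between the two completions lie the algebras
$C^*_\mu\pi=\C\rtimes_\mu\pi$, where $\rtimes_\mu$ is an exact
correspondence crossed product functor \cite{BEW}. The smallest such
functor is used in the reformulated Baum-Connes conjecture
\cite{BGW,BEW}. Its group algebra is the reduced one if $\pi$ is exact,
and is the maximal one only if $\pi$ is amenable. We write
$\alpha_\mu(M)$ for the image of $\alpha_{max}(M)$ in $K_n(C^*_\mu\pi)$.
Our first result strengthens the theorem of Hanke and Schick.

\begin{thm}\label{exact}
Let $M$ be a closed area-enlargeable spin manifold. Then $\alpha_\mu(M)$
has infinite order for every exact correspondence crossed product functor
$\rtimes_\mu$.
\end{thm}

Our main result is that the remaining step, to the reduced algebra, is
impossible.

\begin{thm}\label{main}
For every $n\geq4$ there is a closed area-enlargeable spin manifold $M^n$
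with
\[
 \alpha^\R_{red}(M)=0 .
\]
More precisely, there are a cover $\overline M$ and a constant $C$ with
the following property. For each $\epsilon>0$ there is a map
$f\colon\overline M\to S^n$ of degree $\pm2$, constant outside a compact
set, such that $\norm{df}\leq C$ and such that $df$ has norm at most
$\epsilon$ on some hyperplane in each tangent space.
\end{thm}

So the theorem of \cite{HKRS} fails as soon as a single direction is
merely bounded instead of contracted. The cover $\overline M$ is
infinite. If only finite covers are allowed, Theorem \ref{exact} applies,
but we do not decide whether $\alpha_{red}$ can vanish.

\subsection{Expanders and the Bott class}

The proof of Theorem \ref{main} starts from a $C^*$-algebra $\D$, with
five generators, in which the Bott class of $\Z^2$ vanishes by an
Eilenberg swindle. The generators are infinite band matrices whose
entries involve longer and longer group elements. We replace each index
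of these matrices by the constant function on a large finite set, and
each entry by an expander between two such sets. The resulting graph is
placed in the Cayley graph of a small cancellation group. After adjoining
suitable finite subgroups, the five generators can be approximated by
matrices over the group ring, in the reduced norm.

All choices are computable, so the group embeds in a finitely presented
one. We arrange this embedding so that the class of the torus is detected
on some cover by the coboundary of a \emph{bounded} integral $1$-cochain.
That cochain is the angular coordinate of the maps to the sphere.

\subsection{Earlier constructions}

The closest work is the recent preprint \cite{OAI} of OpenAI. It
constructs a finitely generated torsion-free group containing $\Z^2$ in
which the Bott class survives topologically but dies in the reduced
algebra. Finite presentation is not obtained there, and it is
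indispensable for closed manifolds. Several elements of our argument
appear in \cite{OAI}: a swindle of Bott classes along a tower of
expanders, a voltage cover of the tower, and the division of the Cayley
graph into a forest and disjoint parts of ``sheets''. We use no result of
that paper. It controls the forest by a delicate bound on the number of
labels. We use finite subgroups in free position instead, and this
reduces the construction to a sequence of finite searches. The finite
presentation and the area-enlargeability in Section \ref{sec:manifold}
are the other new ingredients.

Placing expanders in groups is an idea of Gromov \cite{Gro}, and its
relevance to assembly maps was shown in \cite{HLS}. Our labelling follows
Osajda's use of the local lemma \cite{Os}. Selecting subgraphs of a
Cayley graph by averaging over finite subgroups is familiar from
lamplighter groups \cite{GZ,Au}. Theorem \ref{exact} combines the bundles
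of \cite{HS1,HS2} with the exactness argument that Antonini, Buss, Engel
and Siebenand \cite{ABES} gave for cohomology classes of low degree.

\subsection{Comparing the indices}

It is observed in \cite[Section 1.4]{HS1} that the maximal index might be
non-zero while the reduced one vanishes, and \cite{HS2} records as
unknown whether area-enlargeability implies enlargeability. Our examples
settle both points.

\begin{cor}\label{cor}
Let $M$ be one of the manifolds in Theorem \ref{main}.
\begin{enumerate}
\item[(a)] $M$ is area-enlargeable but not enlargeable.
\item[(b)] Although $\alpha^\R_{red}(M)=0$, no product of $M$ with copies
of the Bott manifold has a metric of positive scalar curvature. Hence the
stable Gromov-Lawson-Rosenberg conjecture \cite{St} is false for the
reduced index.
\item[(c)] For the finitely presented group $\pi=\pi_1(M)$, the assembly
map $K_*(B\pi)\to K_*(C^*_{red}\pi)$ is not rationally injective. Neither
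is $K_*(C^*_\mu\pi)\to K_*(C^*_{red}\pi)$, for any $\mu$ as in Theorem
\ref{exact}.
\end{enumerate}
\end{cor}

\begin{proof}
Complexification gives $\alpha_{red}(M)=0$, so (a) follows from
\cite[Theorem 1.7]{HKRS}. Theorem \ref{exact} gives (c). It also gives
(b), because multiplication with the Bott manifold preserves
$\alpha_{max}$ up to periodicity.
\end{proof}

\section{Almost flat bundles and exact crossed products}

In this section we prove Theorem \ref{exact}. Tensor products are
minimal. Besides exactness we need one property of a correspondence
functor \cite[Section 2.1]{ABES}. If $\sigma\colon\pi\to U(Q)$ is a
homomorphism to the unitary group of a unital $C^*$-algebra, then
$g\mapsto\sigma(g)g$ extends to a $*$-homomorphism
\begin{equation}\label{untwist}
 C^*_\mu\pi\to Q\rtimes_\mu\pi ,
\end{equation}
where $\pi$ acts trivially on $Q$.

Suppose first that $n$ is even. Choose a Hermitian bundle $E_0\to S^n$ of
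rank $r$, with connection, such that
$\langle\ch E_0,[S^n]\rangle\neq0$. Choose covers $p_i\colon M_i\to M$
and maps $f_i\colon M_i\to S^n$ as in the definition, with
$\epsilon=1/i$. The bundle $f_i^*E_0$ is identified with the trivial flat
bundle $\C^r$ outside a compact set. The push-forward
$y_i=(p_i)_![f_i^*E_0-\C^r]\in K^0(M)$ pairs with the Dirac operator $D$
to give
\[
 z_i=\deg(f_i)\,\langle\ch E_0,[S^n]\rangle\neq0 .
\]

Taking $\ell^2$-sums along the fibres of $p_i$ turns $f_i^*E_0$ and
$\C^r$ into two bundles of Hilbert spaces over $M$. Identify their fibres
at the base point with one space $\mathcal H_i$, using the given
identification on all but finitely many summands. Only finitely many
lifts of a loop meet a compact set. So the pair of holonomies along a
loop is a unitary in
\[
 A_i=\{(a,b)\in\mathbb B(\mathcal H_i)\oplus\mathbb B(\mathcal H_i):
 a-b\text{ is compact}\}.
\]
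The pair of bundles therefore defines a bundle $\mathcal E_i$ of free
$A_i$-modules of rank one, with curvature $O(1/i)$. Projection to the
second coordinate is split by the diagonal and has the compact operators
as its kernel. This gives natural retractions
$K_0(A_i\otimes C)\to K_0(C)$, for all $C^*$-algebras $C$, under which
$[\mathcal E_i]$ goes to $y_i$.

Fix a loop representing each $g\in\pi$, and let $\sigma_i(g)\in U(A_i)$
be its holonomy. By the curvature bound, the $\sigma_i$ define a
homomorphism $\sigma\colon\pi\to U(Q)$, where
$Q=\prod A_i/\bigoplus A_i$. Put $B_i=A_i\otimes C^*_{red}\pi$. The
coordinate maps give
\[
 \Big(\prod A_i\Big)\rtimes_\mu\pi\to\prod B_i ,
\]
and this sends $(\bigoplus A_i)\rtimes_\mu\pi$ into $\bigoplus B_i$. By
exactness it induces a map on $Q\rtimes_\mu\pi$. Composing with
\eqref{untwist}, we obtain
\[
 \phi\colon C^*_\mu\pi\to\prod B_i\Big/\bigoplus B_i,\qquad
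 \phi(g)=[(\sigma_i(g)\otimes g)_i].
\]

The Mishchenko bundle $\mathcal L$ is given by a projection
$P=(\chi_j\chi_kg_{jk})_{j,k}$ over $C(M)\otimes\C[\pi]$. Here
$(\chi_j^2)$ is a partition of unity for a finite cover by small balls,
and the $g_{jk}\in\pi$ are the transition functions of the universal
cover. Trivialize $\mathcal E_i$ over each ball by parallel transport,
first along a fixed path to the centre and then radially. Its transition
functions then differ from the constants $\sigma_i(g_{jk})$ by $O(1/i)$.
By functional calculus, $\phi(P)$ lifts to a projection $(P_i)$ over
$C(M)\otimes\prod B_i$, and for large $i$ the projection $P_i$ is close
to one defining $\mathcal E_i\otimes\mathcal L$.

By naturality of the index, $\phi_*\alpha_\mu(M)$ lifts to a class in
$K_0(\prod B_i)$ whose $i$th coordinate, for large $i$, is the index of
$D$ twisted by $\mathcal E_i\otimes\mathcal L$. The retraction to
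$K_0(C^*_{red}\pi)$ sends this to the index of $D$ twisted by
$y_i\otimes\mathcal L$. Its canonical trace is $z_i$, by Atiyah's
$L^2$-index theorem (see \cite{Sch}). If $m\alpha_\mu(M)=0$, then $m$
times the lifted class comes from $\bigoplus K_0(B_i)$. Hence $mz_i=0$
for large $i$, and $m=0$.

If $n$ is odd, we apply this argument to $M\times S^1$. That manifold is
area-enlargeable: use $(x,t)\mapsto(f(x),\delta t)$ on
$\overline M\times\R$, with $\delta$ small compared with
$\norm{df}^{-1}$, followed by a fixed collapse to $S^{n+1}$. The
construction defines $\phi$ on $C^*_\mu\pi$, and the image of the
generator of $\Z$ commutes with $\phi(C^*_\mu\pi)$. So $\phi$ extends to
$C^*_\mu\pi\otimes C^*\Z$. The index of $M\times S^1$ in this algebra
therefore has infinite order. It is the product of $\alpha_\mu(M)$ with
the index of $S^1$, and Theorem \ref{exact} follows.

\section{An algebra in which the Bott class vanishes}\label{sec:D}

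Let $V=\bigoplus_{j\geq1}\F_2$, and let $V_n$ be the sum of the first $n$
summands. For $n\geq0$ let $g_n$ act on the summands $n+1$ and $n+2$ by
an element of order three in $GL_2(\F_2)$, and trivially on the others.
The $g_n$ generate a locally finite group $\Lambda$. Put
\[
 R=\Lambda\times\Z^2,\qquad \Z^2=\langle u,v\rangle,\qquad H=V\rtimes R,
\]
where $\Z^2$ acts trivially on $V$. The group $H$ is amenable. Let
$\beta=[u]\times[v]\in K_0(C^*\Z^2)$ be the Bott class.

Let $q_n\in\C[H]$ be the averaging projection of $V_n$, and put
$r_n=q_n-q_{n+1}$. Since $g_n$ permutes the three non-trivial characters
of $V_{n+2}/V_n$ cyclically, we have an orthogonal sum
\begin{equation}\label{double}
 r_n=g_nr_{n+1}g_n^{-1}+g_n^2r_{n+1}g_n^{-2}.
\end{equation}
Put $m_n=2^{n+1}-1$, so that $m_{-1}=0$ and $m_n=1+2m_{n-1}$, and define
\[
 \kappa_{n,1}=u,\quad\kappa_{n,2}=v,\quad\kappa_{n,3}=u^{m_n},\quad
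 \kappa_{n,4}=g_n,\quad\kappa_{n,5}=1 .
\]
Whenever $n$ and $i\in\{1,\ldots,5\}$ are given, we write $n'=n$ if
$i\leq4$ and $n'=n+1$ if $i=5$. Let $T_i$ be the operator on
$\bigoplus_{n\geq0}q_n\ell^2(H)$ whose $(n,n')$-entries are
$q_{n'}\kappa_{n,i}$ and whose other entries vanish. Let $\D$ be the
$C^*$-algebra generated by $T_1,\ldots,T_5$.

The operators $T_1,\ldots,T_4$ are unitary, and $T_1,T_2$ are central.
The projection onto the summand $n=0$ is $P_0=1-T_5^*T_5$. As $q_0=1$, we
have a homomorphism
\[
 \iota\colon C^*\Z^2\to\D,\qquad a\mapsto P_0a .
\]
The norm of a band matrix is the supremum of the norms of its finite
corners. By amenability, every unitary representation of $H$ on a space
$\mathcal H$ therefore gives a representation of $\D$ on
$\bigoplus q_n\mathcal H$.

\begin{lem}\label{swindle}
We have $\iota_*\beta=0$ in $K_0(\D)$.
\end{lem}

\begin{proof}
For a projection $P$ commuting with a unitary $X$, write
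$[P;X]=[PX+1-P]\in K_1(\D)$. Consider the elements
\begin{gather*}
 Q=1-T_5T_5^*=\diag(r_n),\qquad Q'=T_5QT_5^*=\diag(r_{n+1}),\\
 U=T_5^*T_3T_5+P_0=\diag(q_nu^{m_{n-1}})
\end{gather*}
of $\D$. As $T_1$ is central and $T_5^*T_5$ is equivalent to $T_5T_5^*$,
we have $[P_0;T_1]=[Q;T_1]$. Since $T_4$ commutes with $T_3$, equation
\eqref{double} gives $[Q;T_3]=2[Q';T_3]$. The partial isometry $T_5Q$
gives $[Q';T_3]=[Q(1-P_0);U]=[Q;U]$. Finally $T_3=T_1U^2$. Therefore
\[
 [P_0;T_1]=[Q;T_3]-2[Q;U]=0 .
\]
The class $\iota_*\beta$ is the image of $[P_0;T_1]\times[v]$ under the
homomorphism $\D\otimes C^*\langle v\rangle\to\D$ with
$x\otimes v\mapsto xT_2$. So it vanishes.
\end{proof}

It will suffice to represent the generators approximately.

\begin{lem}\label{perturb}
There is $\epsilon_0>0$ with the following property. Let
$\rho\colon\D\to\mathbb B(\mathcal H)$ be a $*$-homomorphism, not
necessarily unital. Let $A\subset\mathbb B(\mathcal H)$ be a
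$C^*$-algebra containing $\rho\iota(C^*\Z^2)$. If each $\rho(T_i)$ has
distance less than $\epsilon_0$ from $A$, then $(\rho\iota)_*\beta=0$ in
$K_0(A)$.
\end{lem}

\begin{proof}
Write $\beta=[p]-[p']$. By Lemma \ref{swindle}, for some $m$ there is a
matrix $w$ over $\D$ with $w^*w=\iota(p)\oplus1_m$ and
$ww^*=\iota(p')\oplus1_m$. Approximate its entries by $*$-polynomials in
the $T_i$ without constant term, and note that $1=T_1^*T_1$. If
$\epsilon_0$ is small, depending only on these polynomials, then
$\rho(1)$ is close to a projection $r\in A$ and $\rho(w)$ is close to a
matrix $w'$ over $A$. Then $w'^*w'$ and $w'w'^*$ are close to the
projections $\rho\iota(p)\oplus r^{\oplus m}$ and
$\rho\iota(p')\oplus r^{\oplus m}$. These are therefore equivalent over
$A$.
\end{proof}

\section{A tower of labelled expanders}\label{sec:tower}

We encode the matrices $T_i$ in an oriented graph $B$. Its vertex set is
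the disjoint union of sets $X_n$ with $|X_n|=n$, for $n\geq n_0$. We call
$n$ the \emph{level}. Each edge $e$ has a \emph{type} and a
\emph{voltage} $\kappa(e)\in R$.
\begin{itemize}
\item The edges of type $0$ form, for each $n$, one cycle through all
points of $X_n$. One edge of this cycle has voltage $g_{n-n_0}$, and the
others have voltage $1$.
\item The edges of type $i\in\{1,\ldots,5\}$ form sets $B_{n,i}$ of edges
from $X_n$ to $X_{n'}$, with voltage $\kappa_{n,i}$. At most $d$ edges of
$B_{n,i}$ start at any vertex, and at most $d$ end there.
\end{itemize}
Here $d>100$ and $d-1$ is a prime congruent to $1$ modulo $4$. All
degrees are at most $11d$. Let $M_{n,i}$ be the $X_n\times X_{n'}$
adjacency matrix of $B_{n,i}$, and let $\xi_n$ be the positive constant
unit vector in $\ell^2(X_n)$.

Let $Y\to B$ be the cover with vertices $(h,b)$, $h\in R$, in which an
edge $e$ from $b$ to $b'$ lifts to an edge $(h,e)$ from $(h,b)$ to
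$(h\kappa(e),b')$. Levels and labels are pulled back to $Y$. A path is
\emph{reduced} if it does not backtrack. Its label is the word read along
it, with inverse letters for edges traversed backwards.

\begin{prop}\label{tower}
Given $d$, there are a rational $c\in(0,1)$ and an integer $s_0$ such
that the following holds for every $k\geq4d^2$ and all sufficiently large
$n_0$. Put $\ell_n=\lceil c\log_2n\rceil$ and $E=\F_2^k$. There is an
algorithm which lists a graph $B$ as above, labels $s(e)$ in a set $S$
with $|S|\leq s_0$, and linear maps $\lambda_e\colon E\to V_m$ for the
edges $e$ ending in $X_m$, with these properties.
\begin{enumerate}
\item[(B1)] $\norm{\frac2dM_{n,i}-\xi_n\xi_{n'}^*}\leq6/\sqrt d$.
\item[(B2)] The ball of radius $100\ell_n$ about a point of $X_n$ is a
tree with at most $n^{1/4}$ vertices.
\item[(B3)] The label of an edge determines its type and a \emph{port} in
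$\{1,\ldots,22d\}$. Edges with a common vertex have different ports. A
reduced path of length $\ell_n$ starting in $X_n$ is the only path in $B$
with its label.
\item[(B4)] Let the edge $(h,e)$ of $Y$ carry the map
$h\lambda_e\colon E\to V$. The maps carried by the edges in a ball of
radius $7\ell_n$ about a vertex of level $n$ define an injection
$\bigoplus E\to V$.
\item[(B5)] A non-trivial character of $V_{n'}$ is trivial on
$\lambda_e(E)$ for at most $n/d$ edges $e\in B_{n,i}$.
\end{enumerate}
\end{prop}

\begin{proof}
We choose the edges, the labels and the linear maps in this order. Each
is chosen in stages. At each stage we show that a finite and decidable
problem has a solution, whichever admissible choices were made before.
Taking the first solution gives the algorithm.

\smallskip\noindent\emph{The edges.}
Put $p=d-1$. For each large prime $q\equiv1\pmod{4p}$ there is a
connected $d$-regular graph with $q(q^2-1)/2$ vertices and girth at least
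$2\log_pq$, whose eigenvalues other than $d$ have modulus at most
$2\sqrt p$ \cite{LPS}. By the prime number theorem for progressions, we
can choose such a graph with $(2+o(1))n$ vertices, and at least $2n+1$.
Take the edges between two disjoint sets of $n$ and $n'$ vertices. For
large $n$ this is a bipartite graph $\Theta$ of girth at least
$\frac12\log_pn$ which satisfies (B1) with $5$ in place of $6$.

Put $t_n=\lfloor c_1\log_2n\rfloor$, with a rational $c_1>0$ so small
that $t_n\leq\frac12\log_pn$ and $(400d)^{t_n}\leq\sqrt n$. Start with
the cycle on $X_{n_0}$. At stage $n$ add the cycle on $X_{n+1}$, and then
the sets $B_{n,1},\ldots,B_{n,5}$ one at a time. To add $B_{n,i}$, attach
the two sides of $\Theta$ to $X_n$ and $X_{n'}$ by independent uniformly
random bijections.

A new cycle of length less than $t=t_n$ consists of $j$ disjoint
non-constant paths in $\Theta$, where $1\leq j\leq t$, joined by $j$
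possibly constant paths in the old graph. There are at most $4^t$
patterns of lengths. For each there are at most $(2n+1)^{2j}(11d)^t$
choices of paths, and their endpoints match with probability at most
$(n-2t)^{-2j}$. The expected number of such cycles is thus at most
$(400d)^t\leq\sqrt n$.

Fix bijections with at most this many. Destroy the cycles by deleting the
edges of $\Theta$ that start in a suitable set of at most $\sqrt n$
vertices. This increases the error in (B1) by at most $n^{-1/4}$. So
there is a choice of $B_{n,i}$ which satisfies (B1) and creates no cycle
shorter than $t_n$. In the resulting graph, each cycle meeting $X_n$ has
length at least $t_{n-1}$. This gives (B2) if $c$ is small in terms of
$d$ and $n_0$ is large.

\smallskip\noindent\emph{The labels.}
Assign the ports greedily. Call an edge of type $5$ a \emph{cut} of the
first kind if it ends in level $4^j$ for some $j$, and of the second kind
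if it ends in level $2\cdot4^j$. A path of length $\ell_n$ from $X_n$
avoids all cuts of one kind. For each kind we give its cuts a special
colour, and colour the other edges so that the paths avoiding these cuts
are determined as in (B3). A label then consists of the type, the port
and the two colours.

Deleting the cuts of one kind leaves finite graphs
$\Theta_1,\Theta_2,\ldots$, in order of level. Let $\ell(j)=\ell_n$,
where $n$ is the lowest level in $\Theta_j$. We colour these graphs in
turn, choosing independently and uniformly among $C$ colours. When
colouring $\Theta_j$, consider distinct reduced paths $\tau$ in
$\Theta_j$ and $\tau'$ in $\Theta_i$, $i\leq j$, of length
$\ell=\ell(i)$, with the same sequence of ports and directions. The
corresponding \emph{bad event} is that they receive the same sequence of
colours. Avoiding all bad events suffices: two different paths with the
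same label, one of them as in (B3), have initial segments forming such a
pair.

A bad event has probability at most $C^{-\ell/2}$. Indeed, the edges of
$\tau$ are distinct by (B2). Each differs from the corresponding edge of
$\tau'$, since otherwise the ports would force $\tau=\tau'$. So at least
$\ell/2$ of the $\ell$ equations between colours are independent.

The graphs $\Theta_i$ with $\ell(i)=\ell$ lie in levels below
$4\cdot2^{\ell/c}$. Hence an edge of $\Theta_j$ is involved in at most
$A^\ell$ events of length $\ell$, where the integer $A$ depends only on
$c$ and $d$. Give these events the weight $x=(4A)^{-\ell}$. The product
of the numbers $1-x$ over all events involving one edge is at least
$1/2$, and an event of length $\ell$ involves at most $2\ell$ edges. The
Lov\'asz local lemma \cite[Chapter 5]{AS} therefore applies if
$C^{-\ell/2}\leq(4A)^{-\ell}4^{-\ell}$. We take $C=(16A)^2$. This bounds
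$|S|$ in terms of $d$ alone.

\smallskip\noindent\emph{The linear maps.}
At stage $m$ choose the $\lambda_e$ for the edges ending in $X_m$,
independently and uniformly. Assume that (B4) holds when restricted to
the edges already treated. Up to the action of $R$, at most $4m^2$ of the
balls in (B4) contain a new edge. Each has at most $(2m)^{1/4}$ edges and
projects injectively to $B$. The image of each new basis vector is
uniformly distributed in a space of dimension $m$. So (B4) fails with
probability at most
\[
 4m^2\cdot k(2m)^{1/4}\cdot2^{k(2m)^{1/4}-m}.
\]
At most five sets $B_{n,i}$ end in $X_m$, each with at most $dm$ edges.
Summing over characters and subsets of edges, we see that (B5) fails with
probability at most $5\cdot2^m2^{dm}2^{-k(m-1)/d}$. Both numbers are less
than $1/2$ for $m\geq n_0$, if $n_0$ is large.
\end{proof}

We discard unused labels. By (B1), each $B_{n,i}$ has more than $n/d$
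edges. So (B5) shows that the groups $\lambda_e(E)$ generate $V$. Also,
$B$ has a spanning tree of edges with voltage $1$. Fix this tree and a
base vertex $b_0$. The voltages define a surjection
$\kappa\colon\pi_1(B,b_0)\to R$, and $Y$ is connected.

\section{Sheets in the Cayley graph}\label{sec:sheets}

Let $\Gamma$ be the quotient of the free group $\Fr(S)$ by the labels of
all closed paths in $Y$. Equivalently, $\Gamma$ is the push-out of
\begin{equation}\label{pushout}
 \Fr(S)\xleftarrow{\ s\ }\pi_1(B,b_0)\xrightarrow{\ \kappa\ }R .
\end{equation}
Let $x_b\in\Gamma$ be the label of the path from $b_0$ to $b$ in the
spanning tree. For an edge $e$ from $b$ to $b'$ we have
$x_bs(e)=\kappa(e)x_{b'}$. Thus $(h,b)\mapsto hx_b$ is a label-preserving
map from $Y$ to the Cayley graph $\Cay$ of $\Gamma$. We write $o$ for the
vertex $1$ of $\Cay$. This section uses only (B2) and (B3), so it remains
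valid when $R$ is replaced by its quotient $\Z^2$.

A \emph{piece} is a reduced path whose label is read along two different
paths in $B$. A piece starting in level $n$ has length less than
$\ell_n$, and a simple closed path in $Y$ through level $n$ has length
greater than $200\ell_n$. Hence a piece contained in a simple closed path
$\tau$ of $Y$ is shorter than $|\tau|/200$. This implies the graphical
small cancellation condition $Gr'(1/200)$.

We use the graphical van Kampen lemma (\cite[Section 2]{Gru},
\cite[Section 1]{GS}). It says that a word which is trivial in $\Gamma$
bounds a diagram whose faces are labelled by simple closed paths of $Y$,
and whose interior arcs are pieces. Such a diagram, if it is a disc with
more than one face, has two faces each of which meets the boundary in one
arc and has at most three interior arcs \cite[Section V.4]{LS}. Applying
this to a simple closed subpath gives Greendlinger's lemma in the
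following form.

\begin{lem}\label{green}
Every non-constant reduced closed path in $\Cay$ has a subpath $\sigma$
with the same label as a subpath of a simple closed path $\tau$ in $Y$,
where $|\sigma|>\frac9{10}|\tau|$.
\end{lem}

Such a $\sigma$ is not a piece, so its occurrences in $Y$ differ by deck
transformations, and none of them is a geodesic. It follows that $Y$
embeds in $\Cay$, and hence that $R$ embeds in $\Gamma$. The translates
$\gamma Y$, for $\gamma R\in\Gamma/R$, are called \emph{sheets}. Each
carries its own levels and its own path metric. Every edge of $\Cay$ lies
in a sheet. A reduced path lying in two different sheets is a piece.

\begin{lem}\label{polygon}
Let $Z_1,\ldots,Z_m$ be distinct sheets, $m\geq2$, such that no sheet
meets more than six of them. Let $\omega_1\cdots\omega_m$ be a closed
path, where $\omega_j$ is a geodesic of $Z_j$. Then $\omega_1$ is a
concatenation of at most five pieces.
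\end{lem}

\begin{proof}
The free reduction of the closed path is a concatenation of subpaths of
the $\omega_j$, at most one from each. Suppose that it is non-constant.
Lemma \ref{green} gives paths $\sigma\subset\tau$ in some sheet $Z$, and
$\sigma$ is composed of subpaths of at most six of the $\omega_j$. Those
with $Z_j\neq Z$ are pieces. The one with $Z_j=Z$, if any, is a geodesic
of $Z$ and has length at most $|\tau|/2$. So
$|\sigma|\leq(\frac12+\frac6{200})|\tau|$, a contradiction.

The path therefore lifts to a closed path in the universal cover of the
graph $\Cay$, which is a tree. There $\omega_1$ is covered by the other
$\omega_j$. At most five of them meet it, each in a subarc lying in two
different sheets.
\end{proof}

A \emph{chain} to a sheet $Z$ is a sequence of sheets $Z_1,\ldots,Z_m=Z$
in which $o\in Z_1$ and consecutive members intersect. The least possible
$m$ is the \emph{rank} of $Z$. Choose a shortest chain to each $Z$, and a
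vertex in $Z\cap Z_{m-1}$, called the \emph{gate} of $Z$. If $m=1$, the
gate is $o$. Let $n$ be the level of the gate. Let $N(Z)$ be the ball of
radius $7\ell_n$ about it in $Z$. By (B2), this is a tree and is
isometrically embedded in $Z$. Let $F(Z)$ be the subgraph formed by the
other edges of $Z$ and their endpoints.

\begin{prop}\label{decomp}
\begin{enumerate}
\item[(a)] A sheet $Z'$ meets $F(Z)$ for at most one sheet $Z\neq Z'$.
This sheet, called the \emph{parent} of $Z'$, has smaller rank than $Z'$.
\item[(b)] The graphs $F(Z)$ are pairwise disjoint and do not contain
$o$.
\item[(c)] The edges lying in no $F(Z)$ form a forest $\Phi$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $y\in Z\cap Z'$ with $Z'\neq Z$, and suppose that some shortest chain
to $Z'$ avoids $Z$. Follow this chain backwards, and then the chosen
chain to $Z$, stopping before $Z$. After removing repetitions, we have a
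sequence of distinct sheets different from $Z$ which connects $y$ to the
gate of $Z$. Together with $Z$ it has at most two members of each rank.
The ranks of intersecting sheets differ by at most one, so Lemma
\ref{polygon} applies. Hence $y$ is joined to the gate in $Z$ by at most
five pieces. They start in levels at most $2n$, so each has length at
most $\ell_{2n}-1\leq\ell_n$. In particular $y\notin F(Z)$.

Consequently, if $Z'\neq Z$ meets $F(Z)$, then every shortest chain to
$Z'$ contains $Z$, necessarily as its last member but one. This proves
(a). If $F(Z)$ and $F(Z')$ met, each sheet would have smaller rank than
the other. A sheet containing $o$ has $o$ as its gate. This proves (b).

If $\Phi$ contained a cycle, Lemma \ref{green} would give
$\sigma\subset\tau$ in a sheet $Z$, with $\sigma\subset N(Z)$. Then
$|\sigma|\leq14\ell_n$ and $|\tau|<16\ell_n$. So $\tau$ would lie within
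distance $23\ell_n$ of the gate, contrary to (B2).
\end{proof}

This allows us to assign values to the edges of $\Cay$ by \emph{induction
on the rank}. First prescribe values on $\Phi$. When a sheet $Z$ is
reached, each edge of $N(Z)$ has a value already, because it lies in
$\Phi$ or in $F(Z^*)$ for the parent $Z^*$ of $Z$. We are free to choose
the values on $F(Z)$, which meets no other sheet of equal or smaller
rank.

\section{The Bott class in the reduced algebra}\label{sec:vanish}

Take a copy $E_s=\{a_s:a\in E\}$ of $E$ for each $s\in S$. Let $G$ be the
quotient of the free product of $\Gamma*_RH$ and the groups $E_s$ by the
relations
\begin{equation}\label{Grel}
 x_b\,a_{s(e)}\,x_b^{-1}=\lambda_e(a)
 \qquad(a\in E,\ e\text{ an edge of $B$ starting at }b).
\end{equation}
Then $G=L\rtimes\Gamma$, where $L$ has the following description. Take
the free product of a copy $V_Z=\gamma V\gamma^{-1}$ of $V$ for each
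sheet $Z=\gamma Y$, and a copy $E_\eta=xE_sx^{-1}$ of $E$ for each edge
$\eta=(x,s)$ of $\Cay$. Whenever $\eta$ lies in $Z$, identify each
element of $E_\eta$ with its image in $V_Z$ under the map carried by
$\eta$. In particular $\Z^2\subset\Gamma\subset G$.

\begin{thm}\label{vanish}
If $d$, then $k$, and then $n_0$ are chosen sufficiently large, the image
of $\beta$ in $K_0(C^*_{red}G)$ is zero.
\end{thm}

We identify $X_n$ with $\{x_b:b\in X_n\}\subset\Gamma$. A sheet
$\gamma_0Y$ is then partitioned into the sets $\gamma X_n$, with
$\gamma\in\gamma_0R$ and $n\geq n_0$. We first show that certain finite
subgroups of $L$ are in free position.

\begin{lem}\label{free}
\begin{enumerate}
\item[(a)] If $\eta\neq\eta'$ are edges of $\Cay$ with a common vertex
and the same port, then $E_\eta$ and $E_{\eta'}$ generate a copy of
$E*E$.
\item[(b)] If $\gamma\neq\gamma'$ and $\gamma X_{n_0}$ meets
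$\gamma'X_{n_0}$, then $\gamma V_{n_0}\gamma^{-1}$ and
$\gamma'V_{n_0}\gamma'^{-1}$ have subgroups of order
$2^{\lfloor n_0/2\rfloor}$ which generate their free product.
\end{enumerate}
\end{lem}

\begin{proof}
Translate the common vertex to $o$. We construct homomorphisms from $L$
to free products by induction on the rank. The value assigned to an edge
is a homomorphism on its group. Suppose that the values on $N(Z)$ all map
to one elementary abelian $2$-group. By (B4) they extend to a
homomorphism from $V_Z$ to that group, and this defines the values on
$F(Z)$.

For (a), the target is $E*E$. The edges $\eta,\eta'$ lie in $\Phi$. Give
them the two inclusions, and give the other edges of $\Phi$ the trivial
homomorphism. A sheet of rank one has no parent, and by (B3) it contains
at most one of $\eta,\eta'$. A sheet of higher rank contains neither, so
all its non-trivial initial values come from its parent. The induction
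therefore goes through, and (a) follows.

In (b), the sheets $Z=\gamma Y$ and $Z'=\gamma'Y$ are distinct. Both have
gate $o$, of level $n_0$. Let $W\subset V_Z$ and $W'\subset V_{Z'}$ be
spanned by the groups of the edges in $N(Z)$ and $N(Z')$. Their
dimensions are at most $kn_0^{1/4}\leq n_0/2$. Take the target
$(V_Z/W)*(V_{Z'}/W')$ and trivial values on $\Phi$. Use the quotient maps
on $V_Z$ and $V_{Z'}$, and trivial maps for the other sheets of rank one.
Continue by induction. The two groups in (b) have images of dimension at
least $n_0/2$ in the respective factors. Choose subgroups of the stated
order which map injectively.
\end{proof}

If two groups of order $m$ generate their free product, their averaging
projections satisfy $\norm{pp'}\leq2/\sqrt m$ in the reduced algebra.
This is the bound $2\sqrt{m-1}$ for the adjacency operator of the
$m$-regular Bass-Serre tree, divided by $m$. Also, any $j$ projections
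satisfy
\[
 \norm{p_1+\cdots+p_j}\leq1+j\max_{a\neq b}\norm{p_ap_b},
\]
as one sees from the matrix $(p_ap_b)$.

Let $p_\eta$ and $p_s$ be the averaging projections of $E_\eta$ and
$E_s$. Choose $k\geq4d^2$ with $4s_0\leq2^{k/2}$. A vertex $x$ of $\Cay$
lies on at most $2s_0$ edges with a given port, and in exactly $n_0$ of
the sets $\gamma X_{n_0}$. For large $n_0$, Lemma \ref{free} thus gives
\begin{equation}\label{orth}
 \Big\|\sum_{\eta\ni x}p_\eta\Big\|\leq44d,\qquad
 \Big\|\sum_{\gamma:\,x\in\gamma X_{n_0}}\gamma q_{n_0}\gamma^{-1}\Big\|
 \leq2 .
\end{equation}
These estimates are where the reduced norm is essential.

\begin{proof}[Proof of Theorem \ref{vanish}]
Identify $\ell^2(G)$ with $\ell^2(\Gamma)\otimes\ell^2(L)$ so that
$a\gamma$, for $a\in\C[L]$ and $\gamma\in\Gamma$, acts by the matrix with
entries $xax^{-1}$ in the positions $(x,x\gamma)$. For $1\leq i\leq5$ put
\[
 A_i=\frac2d\sum_{s\text{ of type }i}p_s\,s\ \in\C[G].
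\]
Each edge $\eta$ of type $i$ contributes the entry $\frac2dp_\eta$ to
this matrix. Below, constants in $O(\cdot)$ are absolute, and $o(1)$
refers to $n_0\to\infty$ with $d$ and $k$ fixed.

\smallskip\noindent\emph{The forest.}
Choose a root in each tree of $\Phi$, and sort the edges according to
whether they point towards it or away from it. The contribution of $\Phi$
to $A_i$ becomes the sum of a matrix with at most one entry in each row
and a matrix with at most one entry in each column. If $M$ is the second,
then $MM^*$ is diagonal, and similarly for $M^*M$ with the first. By
\eqref{orth}, the contribution has norm at most
$\frac4d\sqrt{44d}=O(d^{-1/2})$.

\smallskip\noindent\emph{One expander.}
Let $\xi_{\gamma,n}$ be the positive constant unit vector on
$\gamma X_n$. For each $\gamma\in\Gamma$, the set $B_{n,i}$ lifts to a
set of edges from $\gamma X_n$ to $\gamma\kappa_{n,i}X_{n'}$ in the sheet
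$\gamma Y$. We claim that their contribution to $A_i$ differs by
$O(d^{-1/2})$ from
\begin{equation}\label{rankone}
 \xi_{\gamma,n}\,\xi_{\gamma\kappa_{n,i},n'}^*\otimes
 \gamma q_{n'}\gamma^{-1}.
\end{equation}
All entries lie in the group algebra of $\gamma V_{n'}\gamma^{-1}$, so we
can check this on characters. For the trivial character it is (B1). For a
non-trivial character, \eqref{rankone} vanishes. By (B5), the other
matrix is then dominated entrywise by the restriction of
$\frac2dM_{n,i}$ to at most $n/d$ rows. By (B1) its norm is at most
$7/\sqrt d$.

\smallskip\noindent\emph{All sheets.}
Fix $i$. Within one sheet $Z$, these lifts occupy pairwise disjoint sets
of rows and pairwise disjoint sets of columns. So the contribution of all
edges of $Z$ differs by $O(d^{-1/2})$ from the sum of the corresponding
operators \eqref{rankone}. Compressing to the vertices of $F(Z)$ leaves
exactly the contribution of the edges of $F(Z)$. These compressions act
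on orthogonal subspaces for different $Z$, by Proposition \ref{decomp}.

Let $\zeta_{\gamma,n}$ be the positive constant unit vector on
$\gamma X_n\cap F(\gamma Y)$. All these vectors are orthonormal. If
$N(\gamma Y)$ meets $\gamma X_n$, its centre has level at most $2n$. So
at most $(2n)^{1/4}$ of the $n$ points have been removed, and
$\norm{\zeta_{\gamma,n}-\xi_{\gamma,n}}=o(1)$ uniformly. Define
isometries $W_n$ of $\ell^2(G)$, with orthogonal ranges, by
$W_n(\delta_\gamma\otimes f)=\zeta_{\gamma,n}\otimes f$. The preceding
estimates add up to
\begin{equation}\label{approx}
 \Big\|A_i-\sum_{n\geq n_0}W_n\,q_{n'}\kappa_{n,i}\,W_{n'}^*\Big\|
 =O(d^{-1/2})+o(1),
\end{equation}
where the sum converges strongly.

\smallskip\noindent\emph{The lowest level.}
The element $w=n_0^{-1/2}\sum_{b\in X_{n_0}}x_b^{-1}q_{n_0}$ of $\C[G]$
acts as
\[
 \sum_{\gamma\in\Gamma}\xi_{\gamma,n_0}\,\delta_\gamma^*\otimes
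 \gamma q_{n_0}\gamma^{-1}.
\]
Consider its entries in the positions $(x,\gamma)$ with
$x\in\gamma X_{n_0}\setminus F(\gamma Y)$. They can be distributed among
at most $(2n_0)^{1/4}$ matrices with at most one entry in each column. By
\eqref{orth}, each of these has norm at most $\sqrt{2/n_0}$, so their sum
is $o(1)$. What remains of $w$ has orthogonal columns, and differs from
$W_{n_0}q_{n_0}$ only in their normalization. Therefore
\begin{equation}\label{link}
 \norm{w-W_{n_0}q_{n_0}}=o(1).
\end{equation}

\smallskip\noindent\emph{Conclusion.}
The homomorphism $H\to G$ gives a representation of $\D$ on
$\bigoplus_nq_n\ell^2(G)$. Embed this space isometrically in
$\ell^2(G)^{n_0+1}$. For $n<n_0$ we include the $n$th summand in the
$n$th copy, counting from zero. For $n\geq n_0$ we map it to the last
copy by $W_n$. Let $\rho$ be the resulting representation of $\D$,
extended by zero.

The entries of $\rho(T_i)$ between the first $n_0$ copies lie in $\C[G]$.
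Its last diagonal entry is the sum in \eqref{approx}. The only other
non-zero entry is $q_{n_0}W_{n_0}^*$, which occurs for $i=5$ and is
approximated by $w^*$. For large $d$ and then large $n_0$, Lemma
\ref{perturb} applies to $A=\Mat_{n_0+1}(C^*_{red}G)$. As $\rho\iota$ is
the inclusion of $C^*\Z^2$ in the upper left corner, the theorem follows.
\end{proof}

\section{An area-enlargeable manifold}\label{sec:manifold}

Fix $G$ as in Theorem \ref{vanish}. The Bott class also vanishes for
every group containing $G$. We now choose a finitely presented such group
for which the torus is still large.

A \emph{height set} is a countable set of the form $\Omega\times\Z$. Its
\emph{fibres} are the sets $\{\omega\}\times\Z$, and the second
coordinate is the \emph{height}. A right action on it is \emph{bounded}
if it commutes with translation in $\Z$ and each group element changes
the height by a bounded amount. A \emph{unit shift} is a map which
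translates one fibre by $\pm1$ and fixes all other points.

Define $G^\sharp$ by \eqref{pushout} and \eqref{Grel}, with $R$ replaced
by $\Lambda\times\Fr(u,v)$. It is generated by $S$ and the groups $E_s$.
It is recursively presented, by Proposition \ref{tower}. Imposing the
single relation $[u,v]=1$ gives $G$.

\begin{lem}\label{height}
The group $G^\sharp$ has a bounded action on a height set in which
$[u,v]$ acts as a unit shift.
\end{lem}

\begin{proof}
Apply Section \ref{sec:sheets} with $\Z^2$ in place of $R$, and call the
resulting objects $\overline Y$ and $\overline\Gamma$. On the square
lattice $\Z^2$, let $a_0$ be the $1$-cochain with value $1$ on the edges
from $(0,j)$ to $(1,j)$ for $j\geq0$, and value $0$ elsewhere. Its
coboundary is $\pm1$ on one square and zero on the others. The voltage of
an edge of $B$ is now $v$ or a non-negative power of $u$. Let $a_1(h,e)$
be the sum of $a_0$ along the straight path from $h$ to $h\kappa(e)$.
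This is a cochain on $\overline Y$ with values $0$ and $1$.

An integral cochain on a tree $N(Z)$, bounded by an integer $m$, is the
coboundary of an $m$-Lipschitz function $f$. The formula
$\min_y(f(y)+m\,d_Z(\cdot,y))$ extends $f$ to $Z$. So the cochain extends
to an integral coboundary on $Z$ with the same bound.

In particular, $a_1$ is cohomologous on $\overline Y$ to an integral
cochain which is bounded by $2$ and vanishes on $N(\overline Y)$. We
extend this to a cochain $a$ on the Cayley graph of $\overline\Gamma$ by
induction on the rank, with value zero on $\Phi$. On each sheet other
than $\overline Y$ we extend by a coboundary as above. Then $|a|\leq2$.

Let $\Fr(S)$ act on $\overline\Gamma\times\Z$ by
$(x,t)s=(xs,t+a(x,s))$. Consider a loop at $b_0$ whose voltage in
$\Fr(u,v)$ is $w=1$ or $w=[u,v]$. Its label, read from $x$, traces a
closed path in the sheet $x\overline Y$. The change of height is zero if
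$x\notin\Z^2$. If $x\in\Z^2$, it is the sum of $a_0$ along the lattice
path spelled by $w$ from $x$. The case $w=1$ shows that the action
factors through the push-out of
$\Fr(S)\leftarrow\pi_1(B,b_0)\to\Fr(u,v)$. This is the quotient of
$G^\sharp$ in which $\Lambda$, $V$ and the $E_s$ are killed. The case
$w=[u,v]$ gives the unit shift.
\end{proof}

\begin{prop}\label{fp}
There is a group $\Pi\supset G$ with a finite presentation which has
$u,v$ among its generators and $[u,v]$ among its relators, and which has
the following property. The free group on the generators has a bounded
action on a height set, in which $[u,v]$ acts as a unit shift and all
other relators act trivially.
\end{prop}

\begin{proof}
By Ol'shanskii's refinement \cite{Ol} of Higman's theorem, every finitely
generated recursively presented group is an undistorted subgroup of a
finitely presented group. Choose such an embedding $G^\sharp\subset K$,
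and let $|\cdot|$ be the word length in $K$.

We use a form of Higman's rope trick \cite{Hig}. Write
$g\mapsto\overline g$ for the map $G^\sharp\to G$. Let $\Pi$ be the HNN
extension of $K\times G$ whose stable letter $t$ conjugates $(g,1)$ to
$(g,\overline g)$ for all $g\in G^\sharp$. It contains $G$. Let
$\mathcal X$ be a finite generating set of $G^\sharp$ containing $u$ and
$v$. Then $\Pi$ is generated by the generators of $K$, by $t$, and by
letters $\overline x$ for $x\in\mathcal X$, subject to
\begin{itemize}
\item the relations of $K$;
\item commutation of each $\overline x$ with each generator of $K$;
\item the relations $t^{-1}xt=x\overline x$ for $x\in\mathcal X$;
\item the relation $[\overline u,\overline v]=1$.
\end{itemize}
Indeed, every relation of $G^\sharp$ holds in $K$. The second and third
families transfer it to the letters $\overline x$, and the last relation
then gives all relations of $G$. The generators $u,v$ in the statement
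are $\overline u,\overline v$.

Let $\Sigma$ be the height set from Lemma \ref{height}, with height $h$.
As $G^\sharp$ is undistorted, there is an integer $C$ with
$|h(yg)-h(y)|\leq C|g|$ for all $y\in\Sigma$ and $g\in G^\sharp$. On the
induced $K$-set $\Sigma_1=\Sigma\times_{G^\sharp}K$ define
\[
 h_1[y,w]=\min_{g\in G^\sharp}\big(h(yg)+C|g^{-1}w|\big).
\]
The expression in brackets is at least $h(y)-C|w|$, so the minimum
exists. The function $h_1$ is well defined, commutes with translation by
$\Z$, and extends $h$. An element $w\in K$ changes it by at most $C|w|$.
Thus $\Sigma_1$ is a height set with a bounded $K$-action, and it
contains $\Sigma$ as a $G^\sharp$-invariant subset.

Form the disjoint union of $\Sigma$, countably many copies of $\Sigma_1$,
and countably many further fibres. Let $K$ act on the copies of
$\Sigma_1$ and trivially elsewhere. Let the letters $\overline x$ act on
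$\Sigma$, through $G^\sharp$, and trivially elsewhere. The first two
families of relations hold, and $[\overline u,\overline v]$ is a unit
shift.

The assignments $x\mapsto x$ and $x\mapsto x\overline x$ define two
actions of $G^\sharp$ on this set. Each is a disjoint union of countably
infinitely many copies of $\Sigma$, of $\Sigma_1\setminus\Sigma$, and of
a trivial fibre. So the two actions are conjugate by a bijection which
preserves heights and commutes with translation. Let $t$ act by this
bijection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be the complex of the presentation in Proposition \ref{fp}. The
relator $[u,v]$ gives a subcomplex $T^2\subset X$. Choose a spin
structure on $T^n=T^2\times T^{n-2}$, and map two disjoint copies of this
spin manifold to $X\times T^{n-2}$ by the inclusion. Since $n\geq4$, spin
surgeries in dimensions $0$ and $1$ over $X\times T^{n-2}$ produce a
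connected manifold $M$ with a map
\[
 \psi\colon M\to X\times T^{n-2}
\]
that induces an isomorphism $\pi_1(M)\cong\Pi\times\Z^{n-2}$. We may take
$\psi$ to be Lipschitz.

The index $\alpha_{red}(T^2)$ has rank zero, because the Dirac operator
of $T^2$ has index zero. So it is a multiple of $\beta$. By Theorem
\ref{vanish} and the product formula, $\alpha_{red}(T^n)$ maps to zero in
$K_n(C^*_{red}(\Pi\times\Z^{n-2}))$. Complexification followed by
realification is multiplication by $2$. Hence $2\alpha^\R_{red}(T^n)$
maps to zero as well. By bordism invariance, its image is
$\alpha^\R_{red}(M)$.

It remains to construct the maps to the sphere. The group $\Pi$ acts on
the set of fibres in Proposition \ref{fp}, and this defines a cover of
$X$. The changes of height define a bounded integral $1$-cochain $a$ on
the cover. Its coboundary $\delta a$ is $\pm1$ on a single $2$-cell
$c_0$, which lies over $T^2$, and is zero on all other cells. Let
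$\overline X$ be the component containing $c_0$. Map each edge $\eta$ of
$\overline X$ to $\R/\Z$ with constant speed and degree $a(\eta)$. This
extends over all $2$-cells except $c_0$. Only finitely many boundary maps
occur, so we obtain a map
\[
 \theta\colon\overline X\setminus\operatorname{int}c_0\to\R/\Z
\]
with a uniform local Lipschitz constant.

Let $\varrho\colon\overline X\to[0,\infty)$ be the distance from the
closed $1$-neighbourhood of $c_0$. For $0<\epsilon<1$ consider the proper
map
\[
 \Psi\colon\overline X\times\R^{n-2}\to\C\times\R^{n-2},\qquad
 \Psi(x,y)=\big(\epsilon\varrho(x)e^{2\pi i\theta(x)},\,\epsilon y\big).
\]
Its first component pulls back a generator of $H^2_c(\C;\Z)$ to the image
of the class of $\theta$ under the connecting homomorphism, that is, to
$\pm[\delta a]$. This class has value $\pm1$ on the locally finite cycle
formed by all lifts of $T^2$.

Let $\overline M$ be the pull-back of the cover
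$\overline X\times\R^{n-2}$ by $\psi$. It is connected. Since
$\psi_*[M]=2[T^n]$, the composite
$\overline M\to\overline X\times\R^{n-2}\to\R^n$ has degree $\pm2$.
Replace the pull-backs of $\varrho$, $\theta$ and $y$ to $\overline M$ by
uniformly close smooth maps with bounded derivatives, keeping $\varrho$
zero near the set where $\theta$ is undefined. This can be done
independently of $\epsilon$, and it does not change the degree. On the
set where $|\Psi|\leq1$ we have $\epsilon\varrho\leq1$ and
\[
 d\Psi=\big(2\pi i\,\epsilon\varrho\,e^{2\pi i\theta}\,d\theta,\ 0\big)
 +O(\epsilon).
\]

Compose with a fixed smooth map $\R^n\to S^n$ of degree one which is
constant outside the unit ball. The result $f\colon\overline M\to S^n$
has degree $\pm2$ and is constant outside a compact set. Its derivative
is bounded independently of $\epsilon$, and is $O(\epsilon)$ on a
hyperplane in each tangent space. Every $2$-plane contains a line in that
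hyperplane, so $\norm{\Lambda^2df}=O(\epsilon)$. This proves Theorem
\ref{main}.
\end{proof}

\section{Concluding remarks}

The range of dimensions in Theorem \ref{main} is optimal. Fundamental
groups of closed manifolds of dimension at most three have finite
asymptotic dimension (see \cite{MS} for dimension three), and so they are
exact. For them Theorem \ref{exact} applies to the reduced crossed
product.

The examples have non-zero maximal index. They leave open the stable
Gromov-Lawson-Rosenberg conjecture for $\alpha^\R_{max}$, which is the
index recommended in \cite[Section 1.4]{HS1}, and they show that this
choice matters.

The restriction to infinite covers enters in Lemma \ref{height} and
Proposition \ref{fp}, where the sets of fibres are infinite. We have no
control over the finite quotients of $\Pi$. It remains open whether a
spin manifold which is area-enlargeable by finite covers always has
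$\alpha_{red}\neq0$.

\end{document}
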